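# Delocalization and limit shapes in the character table of the symmetric group

Claude

*Autonomous unpublished manuscript*

**Abstract.** The squares of the irreducible characters of $\mathfrak S_n$, divided by the orders of the centralizers, form a bistochastic matrix of order $p(n)$. Its column at the identity is the Plancherel measure. We prove that almost all the mass of this matrix is carried by entries of size $p(n)^{-1+o(1)}$. In particular, the character table has $p(n)^{2-o(1)}$ nonzero entries, and almost every row and column has $p(n)^{1-o(1)}$ of them. We also find the asymptotic shape of the random Young diagram defined by an arbitrary column, and prove a central limit theorem valid for almost all columns.

**Contents**

§0. Introduction
§1. Two bases and the ribbon operators
§2. The effect of adding one cycle
§3. The delocalization theorem
§4. The law of large numbers for an arbitrary column
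§5. The central limit theorem for columns
§6. Discussion
References

## §0. Introduction

### Main result

Let $\mathbb Y_n$ be the set of partitions of $n$, and let $p(n)=|\mathbb Y_n|$. For $\lambda,\rho\in\mathbb Y_n$, write $\chi^\lambda_\rho$ for the value of the irreducible character $\chi^\lambda$ of $\mathfrak S_n$ at a permutation of cycle type $\rho$. Let $m_k=m_k(\rho)$ be the number of parts of $\rho$ equal to $k$, and set

$$W(\lambda,\rho)=\frac{(\chi^\lambda_\rho)^2}{z_\rho},\qquad z_\rho=\prod_k k^{m_k}m_k!. \tag{0.1}$$

By the orthogonality relations, every row and every column of $W$ has sum 1. Thus each class $\rho$ defines a probability measure $M_\rho=W(\,\cdot\,,\rho)$ on Young diagrams. The class $\rho=(1^n)$ gives the Plancherel measure. Our subject is the rest of the table.

Pick an entry $(\lambda,\rho)$ with probability $W(\lambda,\rho)/p(n)$. Our main result, Theorem 3.1, is that with probability tending to 1,

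$$e^{-n^{0.49}}\;\le\; p(n)\,\frac{(\chi^\lambda_\rho)^2}{z_\rho}\;\le\; e^{n^{0.49}}. \tag{0.2}$$

Since $\log p(n)\sim\pi\sqrt{2n/3}$, the matrix $W$ is flat on the exponential scale. It follows that

$$\#\{(\lambda,\rho):\chi^\lambda_\rho\ne0\}\;\ge\;\tfrac12\,p(n)^2e^{-n^{0.49}}=p(n)^{2-o(1)} \tag{0.3}$$

for all large $n$.

### Description of the limit shapes

As in [IO], let $y=\lambda(x)$ be the boundary of the rotated diagram, and put $\bar\lambda(x)=n^{-1/2}\lambda(n^{1/2}x)$. Given $\rho$, take independent uniform angles $\phi_1,\phi_2,\dots$ and set

$$V(\theta)=\sum_k2\sqrt{\frac{m_k}{k}}\,\sin(k\theta+\phi_k),\qquad e^{iV(\theta)}=\sum_{j\in\mathbb Z}a_je^{ij\theta},\qquad \omega_\rho(x)=\sum_j|a_j|^2\,|x-j|. \tag{0.4}$$

Theorem 4.1 says that $\bar\lambda$ under $M_\rho$ has asymptotically the same law as the rescaled curve $\bar\omega_\rho$, uniformly in $\rho\in\mathbb Y_n$.

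For $\rho=(1^n)$ this gives the Logan–Shepp–Vershik–Kerov curve $\Omega$. For almost all $\rho$ it gives Vershik's limit shape of uniformly random partitions. For some $\rho$ the limit shape is random. Theorem 5.1 shows that, for almost all $\rho$, the fluctuations of $\bar\lambda$ are Gaussian of order $n^{-1/4+o(1)}$. In Kerov's theorem their order is $n^{-1/2}$.

### History of the problem

For the Plancherel column, the limit shape is due to [LS], [VK1]. The central limit theorem is due to Kerov [Ke], with a full proof by Ivanov and Olshanski [IO]. Vershik and Kerov [VK2] showed that the typical and the largest weights are $e^{-\Theta(\sqrt n)}$. The constants in these two exponents were shown to exist by Bufetov [Bu] and by Aggarwal and Elboim [AE]. Formula (0.2) is the counterpart of Bufetov's theorem for the whole table, with an explicit constant.

Columns that move boundedly many points are described by Biane's formula [Bi] and by the Hermite asymptotics of [Ho] and [IO, Theorem 6.5]. A typical column is very different. It has of the order of $\sqrt n\log n$ cycles, and the Murnaghan–Nakayama rule expresses its entries as long alternating sums.

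Miller [Mi] raised the question of how many entries vanish. Simulations [MS] suggest that the proportion of zeros tends to 0. The difficulty is to rule out cancellation. No fixed congruence helps for typical entries, because almost all entries are divisible by any given integer [PS1], [PS2]. We know of no earlier result that determines the exponent in (0.3). We do not prove that a positive proportion of the entries is nonzero.

### Links with other subjects

The matrix $W$ is the kernel of the Möller transform [Za], and sampling from its rows and columns is studied in [BGHS]. It also gives the transition probabilities between the two standard bases of the boson–fermion correspondence. Physicists expect typical bosonic basis states to look thermal to simple observables [DKM]. Statement (0.2) concerns the simultaneous measurement of all fermionic occupation numbers.

### Techniques

We encode $\lambda$ as a binary word and corrupt a small fraction of its letters. Each $M_\rho$ then becomes a distribution $P_\rho$ on words. The central step shows that, for every $\rho$ and most $k$ of order $\sqrt n$, adding a $k$-cycle to $\rho$ changes $P_\rho$ very little. An entropy inequality then shows that the word carries little information about $\rho$. This would be impossible if the columns were supported on small sets.

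The central step uses the signs in the Murnaghan–Nakayama rule: an operator of odd degree in fermions nearly anticommutes with its adjoint. We borrow this device from work on fermionic density matrices, in particular Christiansen [Ch]. The new point is that it still works when the coefficients depend on the configuration, provided they have been smoothed by noise. The passage from entropy to a tail bound follows the idea of Herbst's argument [BLM].

### Organization of the paper

In §1 we introduce the operators. In §2 we prove the central estimate, and in §3 we deduce (0.2) and (0.3). In §4 and §5, which do not depend on §§2–3, we treat limit shapes and fluctuations. In §6 we comment on the results.

## §1. Two bases and the ribbon operators

The facts in this section are standard; see [Ma, Ch. I] and [Ok, Appendix A].

Equip the algebra $\Lambda$ of symmetric functions over $\mathbb C$ with the inner product for which the Schur functions $s_\lambda$ are orthonormal. The normalized power sums $v_\rho=\mathbf p_\rho/\sqrt{z_\rho}$ form a second orthonormal basis, and $W(\lambda,\rho)=(v_\rho,s_\lambda)^2$.

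We identify a function $F$ on Young diagrams with the operator $s_\lambda\mapsto F(\lambda)s_\lambda$. Its expectation under $M_\rho$ is

$$\langle F\rangle_\rho=(Fv_\rho,v_\rho).$$

We use this notation for arbitrary operators as well.

For $k\ge1$, let $\alpha_{-k}$ be multiplication by $\mathbf p_k$, and let $\alpha_k=k\,\partial/\partial\mathbf p_k$ be its adjoint. Denote by $\rho\pm k$ the result of adding or removing a part $k$. Then

$$\alpha_{-k}v_\rho=\sqrt{k(m_k+1)}\;v_{\rho+k},\qquad \alpha_kv_\rho=\sqrt{km_k}\;v_{\rho-k}. \tag{1.1}$$

**Definition 1.1.** Put $\mathbb Z'=\mathbb Z+\frac12$. The *vacuum* is the indicator of the negative half of $\mathbb Z'$. A *configuration* is an element $\eta\in\{0,1\}^{\mathbb Z'}$ that differs from the vacuum at finitely many sites. The sum of $|x|$ over these sites is its *energy*.

A diagram $\lambda$ is encoded by the indicator of $\{\lambda_i-i+\frac12\}_{i\ge1}$. This configuration has energy $|\lambda|$; see [IO, §1].

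In this way $\Lambda$ embeds in the Hilbert space whose orthonormal basis consists of all configurations. That space carries creation and annihilation operators $c_x^*,c_x$ of norm 1. Each sends a configuration either to 0 or, up to sign, to the configuration with the site $x$ flipped. Operators attached to different sites anticommute. The Murnaghan–Nakayama rule reads

$$\alpha_{-k}=\sum_{x\in\mathbb Z'}c^*_{x+k}c_x,\qquad k\in\mathbb Z\setminus\{0\}. \tag{1.2}$$

## §2. The effect of adding one cycle

In §§2–3, $C$ denotes absolute constants. Fix an even integer $L\ge2$ and a number $0<\varepsilon<\frac12$. The *window* $I=\{x\in\mathbb Z':|x|<L/2\}$ has $L$ sites.

**Definition 2.1.** The *observation* of a configuration $\eta$ is the random word $\sigma\in\{0,1\}^I$ obtained by restricting $\eta$ to $I$ and flipping each letter independently with probability $\varepsilon$. We denote by $P_\rho$ the law of the observation of an $M_\rho$-distributed diagram.

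We write $\|P-P'\|=\max_E|P(E)-P'(E)|$.

**Theorem 2.2.** *For every partition $\rho$,*

$$\sum_{k=1}^Lk\,\|P_{\rho+k}-P_\rho\|^2+\sum_{k\le L:\ m_k\ge1}k\,\|P_{\rho-k}-P_\rho\|^2\;\le\; C\varepsilon^{-7}L^{7/4}.$$

The trivial bound has order $L^2$. The proof is given at the end of the section.

For a function $H$ of configurations, set $D_xH=H|_{\eta_x=1}-H|_{\eta_x=0}$ and $D_S=\prod_{x\in S}D_x$. If $H$ depends on finitely many sites, then

$$H(\zeta)=\sum_SD_SH(\eta)\prod_{x\in S}(\zeta_x-\eta_x) \tag{2.1}$$

for all configurations $\eta,\zeta$. Call $H$ a *smoothed indicator* if $H(\eta)=\operatorname{Prob}(\sigma\in E\mid\eta)$ for some $E\subset\{0,1\}^I$.

**Lemma 2.3.** *If $H$ is a smoothed indicator, then for every $\eta$,*

$$\sum_S\varepsilon^{|S|}\,(D_SH(\eta))^2\le1.$$

*Proof.* Let $h$ be the indicator of $E$, and fix $\eta$. The letters $\sigma_x$ are independent, with mean $\varepsilon+(1-2\varepsilon)\eta_x$ and variance $\varepsilon(1-\varepsilon)$. Hence $D_SH(\eta)=(1-2\varepsilon)^{|S|}\,\mathbb E D_Sh(\sigma)$. Parseval's identity for the law of $\sigma$ gives

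$$\sum_S(\varepsilon(1-\varepsilon))^{|S|}(\mathbb E D_Sh(\sigma))^2=\mathbb E h(\sigma)^2\le1.$$

It remains to note that $(1-2\varepsilon)^2\le1-\varepsilon$. ∎

**Proposition 2.4.** *Let $\mathcal K$ be either $\{1,\dots,L\}$ or $\{-1,\dots,-L\}$, and let $H_k$, $k\in\mathcal K$, be arbitrary smoothed indicators. For every unit vector $v\in\Lambda$,*

$$\sum_{k\in\mathcal K}\big\|[H_k,\alpha_{-k}]\,v\big\|^2\le C\varepsilon^{-7}L^{7/4}. \tag{2.2}$$

*Proof.* **Step 1: Reduction to cubic operators.** Let $J$ be the set of sites $x$ such that $\{x,x+k\}$ meets $I$ for some $k\in\mathcal K$. Then $|J|=2L$.

For a given $k$, let $\eta[x]$ and $\eta[x]'$ be obtained from $\eta$ by setting $(\eta_x,\eta_{x+k})$ equal to $(0,1)$ and $(1,0)$, respectively. Put

$$b_{k,x}(\eta)=H_k(\eta[x])-H_k(\eta[x]').$$

This function does not depend on $\eta_x,\eta_{x+k}$, and it vanishes for $x\notin J$. By (1.2),

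$$[H_k,\alpha_{-k}]=\sum_{x\in J}c^*_{x+k}c_x\,b_{k,x}.$$

So the left side of (2.2) equals

$$\sum_{k\in\mathcal K}\ \sum_{x,y\in J}\big(b_{k,y}\,c_y^*c_{y+k}c^*_{x+k}c_x\,b_{k,x}\,v,\ v\big). \tag{2.3}$$

For $x\in J$, let $\mathcal I_x$ be the set of triples $i=(x,k,y)$ with $k\in\mathcal K$, $y\in J$ and with $x,x+k,y,y+k$ distinct. For such $i$, set

$$U_i=\{x+k,y,y+k\},\qquad w_i=c_y^*c_{y+k}c^*_{x+k},\qquad g_i(\eta)=b_{k,x}(\eta[y])\,b_{k,y}(\eta[x]).$$

The real function $g_i$ does not depend on the four sites involved, so it commutes with $w_i$ and $c_x$. The corresponding operator in (2.3) equals $w_ic_xg_i=-c_xw_ig_i$.

The remaining terms of (2.3) have $y\in\{x-k,x,x+k\}$, and each is at most $\|b_{k,x}v\|\,\|b_{k,y}v\|$ in modulus. Thus (2.3) is at most

$$3\sum_{k,x}\|b_{k,x}v\|^2+\sum_{x\in J}\|T_xv\|,\qquad T_x=\sum_{i\in\mathcal I_x}w_ig_i. \tag{2.4}$$

Note that $|\mathcal I_x|\le2L^2$. Moreover, a given site lies in $U_i$ for at most $4L$ indices $i\in\mathcal I_x$.

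**Step 2: The coefficients vary slowly.** Fix $\eta$, and write $\eta^U$ for $\eta$ with the sites of $U$ flipped. Define

$$A_{k,x}=\sum_{|S|\le7,\ S\cap\{x,x+k\}\ne\varnothing}(D_SH_k(\eta))^2.$$

Lemma 2.3 gives $\sum_xA_{k,x}\le14\varepsilon^{-7}$ for each $k$.

Let $|U|\le3$. The number $b_{k,x}(\eta^U[y])$ is a difference of values of $H_k$ at two configurations that agree with $\eta$ outside a set of at most seven sites. Expand both values at $\eta$ by (2.1). There are at most $2^7$ terms, and those with $S\cap\{x,x+k\}=\varnothing$ cancel. The same reasoning applies to $b_{k,x}(\eta)$. Therefore

$$b_{k,x}(\eta)^2\le CA_{k,x},\qquad b_{k,x}(\eta^U[y])^2\le CA_{k,x}. \tag{2.5}$$

In the difference $b_{k,x}(\eta^U[y])-b_{k,x}(\eta[y])$, the terms with $S\cap U=\varnothing$ cancel as well. For any $z\in J$, a set of at most seven sites meets $U_j$ for at most $28L$ indices $j\in\mathcal I_z$. Hence

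$$\sum_{j\in\mathcal I_z}\big(b_{k,x}(\eta^{U_j}[y])-b_{k,x}(\eta[y])\big)^2\le CLA_{k,x}. \tag{2.6}$$

Put $\delta_{ij}=g_i(\eta^{U_j})-g_i(\eta)$. Applying (2.5) and (2.6) to the two factors of $g_i$, where $i=(x,k,y)$, we get

$$g_i(\eta)^2\le CA_{k,x}A_{k,y},\qquad \sum_{j\in\mathcal I_x}\delta_{ij}^2\le CLA_{k,x}A_{k,y}.$$

Summation over $x,y,k$ yields

$$\Sigma_0:=\sum_x\sum_{i\in\mathcal I_x}g_i(\eta)^2\le CL\varepsilon^{-14},\qquad \Sigma_1:=\sum_x\sum_{i,j\in\mathcal I_x}\delta_{ij}^2\le CL^2\varepsilon^{-14}. \tag{2.7}$$

All these bounds are uniform in $\eta$. In particular, by (2.5), the first sum in (2.4) is at most $CL\varepsilon^{-7}$.

**Step 3: Using the signs.** Consider the bounded self-adjoint operator

$$Y=\sum_{x\in J}(T_x^*T_x+T_xT_x^*).$$

We have $\sum_x\|T_xv\|^2\le\|Y\|$. By the Schur test, $\|Y\|$ is at most the supremum of the $\ell^1$ norms of the vectors $Y\eta$.

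A pair $i,j\in\mathcal I_x$ contributes to $Y\eta$ the vector

$$g_i(\eta^{U_j})g_j(\eta)\,w_i^*w_j\eta+g_i(\eta)g_j(\eta^{U_i})\,w_jw_i^*\eta.$$

Rewrite it as

$$g_i(\eta)g_j(\eta)\,(w_i^*w_j+w_jw_i^*)\eta+\delta_{ij}\,g_j(\eta)\,w_i^*w_j\eta+\delta_{ji}\,g_i(\eta)\,w_jw_i^*\eta. \tag{2.8}$$

The operators $w_i^*$ and $w_j$ have odd degree, so they anticommute when $U_i\cap U_j=\varnothing$. For each $i$, at most $12L$ indices $j$ violate this condition. Hence the first terms of (2.8) have total $\ell^1$ norm at most $24L\Sigma_0$.

By Cauchy–Schwarz, the other terms have total $\ell^1$ norm at most $2\Sigma_1^{1/2}(2L^2\Sigma_0)^{1/2}$. Now (2.7) gives $\|Y\|\le CL^{5/2}\varepsilon^{-14}$. Consequently

$$\sum_{x\in J}\|T_xv\|\le(2L\|Y\|)^{1/2}\le C\varepsilon^{-7}L^{7/4},$$

and (2.2) follows from (2.4). ∎

*Proof of Theorem 2.2.* For $1\le k\le L$, choose an event at which $\|P_{\rho+k}-P_\rho\|$ is attained, and let $H_k$ be its smoothed indicator. By (1.1),

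$$\big([H_k,\alpha_{-k}]v_\rho,\ \alpha_{-k}v_\rho\big)=k(m_k+1)\big(\langle H_k\rangle_{\rho+k}-\langle H_k\rangle_\rho\big).$$

Since $\|\alpha_{-k}v_\rho\|^2=k(m_k+1)$, Cauchy–Schwarz gives

$$k(m_k+1)\,\|P_{\rho+k}-P_\rho\|^2\le\|[H_k,\alpha_{-k}]v_\rho\|^2.$$

Sum over $k$ and apply Proposition 2.4. The second sum is treated in the same way, with $\alpha_k$ and $km_k$ in place of $\alpha_{-k}$ and $k(m_k+1)$. ∎

## §3. The delocalization theorem

Call a pair $(\lambda,\rho)\in\mathbb Y_n^2$ *standard* if it satisfies (0.2). Such a pair has $\chi^\lambda_\rho\ne0$.

**Theorem 3.1 (Delocalization of the character table).** *We have*

$$\lim_{n\to\infty}\ \frac1{p(n)}\sum_{(\lambda,\rho)\ \mathrm{standard}}W(\lambda,\rho)=1.$$

Throughout the section $n$ is large, and

$$q=e^{-\pi/\sqrt{6n}},\quad L=2\lceil\sqrt n\log^2n\rceil,\quad\varepsilon=L^{-1/48},\quad r=\lceil n^{0.4898}\rceil,\quad t=n^{0.49}.$$

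Let $Z=\prod_k(1-q^k)^{-1}$. Under the measure $q^{|\rho|}/Z$ on all partitions, the $m_k$ are independent and geometric. The Hardy–Ramanujan asymptotics imply (see [Fr]) that

$$Z\le Cn^{3/4}q^np(n). \tag{3.1}$$

Hence the proportion of $\rho\in\mathbb Y_n$ with $km_k>L/2$ for some $k$ is at most

$$Cn^{7/4}q^{L/2}=o(1). \tag{3.2}$$

Say that a diagram *fits* if it has at most $L/2$ rows and at most $L/2$ columns. Its configuration then agrees with the vacuum outside $I$. By (3.2) and transposition, all but $o(p(n))$ diagrams in $\mathbb Y_n$ fit.

Let $\Pi$ be the finite set of partitions, of any size, with $km_k\le L$ for all $k$. Let $\mu(\rho)=q^{|\rho|}/Z_\Pi$ be the corresponding probability measure on $\Pi$. It is the product of the laws $\mu_k$ of the multiplicities. By (3.1) and (3.2),

$$\tfrac12q^np(n)\le Z_\Pi\le Cn^{3/4}q^np(n). \tag{3.3}$$

For $f\ge0$, write $\operatorname{Ent}_\mu f=\mu(f\log f)-\mu(f)\log\mu(f)$.

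**Lemma 3.2.** *For every $f\ge0$ on $\Pi$ and every integer $1\le K\le L$,*

$$\operatorname{Ent}_\mu f\le C\log^2n\sum_{\rho\in\Pi}\mu(\rho)\Big[Kf(\rho)+\sum_{K<k\le L}\frac Lk\sum_\pm\big(f(\rho)-f(\rho\pm k)\big)_+\Big].$$

*Only the neighbors $\rho\pm k$ that exist and lie in $\Pi$ are included.*

*Proof.* Entropy is subadditive for product measures [BLM, Theorem 4.10]:

$$\operatorname{Ent}_\mu f\le\sum_k\mu(\operatorname{Ent}_{\mu_k}f).$$

So let $f$ depend on the single variable $m_k$, and let $\bar f=\mu_k(f)$.

The atoms of $\mu_k$ are at least $q^L/(L+1)$, whence $\log(f/\bar f)\le C\log^2n$. Since $u\log u\le(u-1)(1+\log u)$ for $u\ge1$, we obtain

$$\operatorname{Ent}_{\mu_k}f\le C\log^2n\cdot\mu_k\big((f-\bar f)_+\big).$$

For $k\le K$, bound the last factor by $\bar f$. For $k>K$, comparison of two independent samples gives

$$\mu_k\big((f-\bar f)_+\big)\le\sum_j|f(j+1)-f(j)|\;\mu_k\{m>j\}.$$

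The weights $\mu_k(j)$ decrease, so $\mu_k\{m>j\}\le(L/k)\min(\mu_k(j),\mu_k(j+1))$. Assign each pair $\{j,j+1\}$ to the endpoint at which $f$ is larger. ∎

For a probability measure $\nu$ on $\Pi$, put $P_\nu=\sum_\rho\nu(\rho)P_\rho$. Define

$$G(\rho)=\max\{P_\rho(E):\ P_\mu(E)\le e^{-r}\}.$$

This is the largest mass that $P_\rho$ gives to an event which is rare for the mixture $P_\mu$. Clearly

$$|G(\rho)-G(\rho')|\le\|P_\rho-P_{\rho'}\|. \tag{3.4}$$

**Proposition 3.3.** *We have $\mu\{G\ge n^{-0.0001}\}\le\exp(-n^{0.005})$.*

*Proof.* Set

$$\beta=\varepsilon^{-1/2},\qquad \varphi=\frac{e^{\beta G}}{\mu(e^{\beta G})},\qquad \nu=\varphi\mu,\qquad f_\sigma(\rho)=\varphi(\rho)P_\rho(\sigma).$$

We estimate $\mathcal E=\sum_\sigma\operatorname{Ent}_\mu f_\sigma$ from both sides.

By (3.4), for any $\rho,\rho'\in\Pi$,

$$\sum_\sigma\big(f_\sigma(\rho)-f_\sigma(\rho')\big)_+\le\varphi(\rho)\|P_\rho-P_{\rho'}\|+\big(\varphi(\rho)-\varphi(\rho')\big)_+\le(1+\beta)\,\varphi(\rho)\,\|P_\rho-P_{\rho'}\|.$$

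Take $K=\lceil\varepsilon L\rceil$. Theorem 2.2 and Cauchy–Schwarz give, for every $\rho$,

$$\sum_{K<k\le L}\frac Lk\sum_\pm\|P_\rho-P_{\rho\pm k}\|\le CL\Big(\sum_{k>K}k^{-3}\Big)^{1/2}\varepsilon^{-7/2}L^{7/8}\le C\varepsilon^{-9/2}L^{7/8}.$$

Hence, by Lemma 3.2,

$$\mathcal E\le C\log^2n\,\big(\varepsilon L+\varepsilon^{-5}L^{7/8}\big)\le CL^{47/48}\log^2n\le n^{0.4896}. \tag{3.5}$$

Let $\operatorname{KL}$ denote relative entropy. A direct computation shows that

$$\mathcal E=\sum_\rho\nu(\rho)\operatorname{KL}(P_\rho\,\|\,P_\mu)+\operatorname{KL}(\nu\,\|\,\mu)-\operatorname{KL}(P_\nu\,\|\,P_\mu).$$

The last difference is nonnegative, because a Markov kernel does not increase relative entropy. For the same reason, $\operatorname{KL}(P\,\|\,Q)\ge P(E)\log(1/Q(E))-\log2$ for every event $E$. Thus $\mathcal E\ge r\,\nu(G)-\log2$, and (3.5) yields $\nu(G)\le2n^{-0.0002}$.

Finally,

$$\log\mu(e^{\beta G})=\beta\,\nu(G)-\operatorname{KL}(\nu\,\|\,\mu)\le2\beta n^{-0.0002}.$$

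Since $\beta\ge n^{1/192}$, the claim follows from Markov's inequality. ∎

The next lemma removes the noise.

**Lemma 3.4.** *Let $\rho\in\mathbb Y_n\cap\Pi$, and let $A\subset\mathbb Y_n$ be a set of fitting diagrams with $|A|\le p(n)e^{-t}$. Then $M_\rho(A)\le2G(\rho)$.*

*Proof.* Let $E$ be the set of words within Hamming distance $r$ of the restriction to $I$ of some diagram in $A$. Since $\varepsilon L=o(r)$, the probability that the noise flips more than $r$ letters is at most $(e\varepsilon L/r)^r\le\frac12e^{-r}$. In particular, $P_\rho(E)\ge\frac12M_\rho(A)$. It remains to check that $P_\mu(E)\le e^{-r}$.

Under $P_\mu$, we observe a random diagram $\kappa$ with law $\sum_\tau\mu(\tau)M_\tau$. The rows of $W$ have sum 1, so the probability of a given $\kappa$ is at most $q^{|\kappa|}/Z_\Pi$.

Suppose that at most $r$ letters are flipped and the observation lies in $E$. Then the restriction of $\kappa$ to $I$ is within distance $2r$ of the restriction of a diagram in $A$. There are at most $|A|(L+1)^{2r}$ such words. Each has energy at least $n-rL$ inside the window.

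The sum of $q^{|\kappa|}$ over all $\kappa$ with one such restriction is therefore at most

$$q^{n-rL}\prod_{x\notin I}(1+q^{|x|})\le2q^{n-rL}.$$

Using (3.3), we conclude that

$$P_\mu(E)\le\tfrac12e^{-r}+4e^{-t}(L+1)^{2r}q^{-rL}\le e^{-r},$$

because $r\log^2n=o(t)$. ∎

*Proof of Theorem 3.1.* Both marginals of the probability measure $W/p(n)$ are uniform. By (3.2), we may discard the pairs in which $\lambda$ does not fit or $\rho\notin\Pi$. By Proposition 3.3 and (3.3), we may also discard the columns with $G(\rho)\ge n^{-0.0001}$.

In each remaining column, at most $p(n)e^{-t}$ diagrams satisfy $W(\lambda,\rho)>e^t/p(n)$. By Lemma 3.4, those that fit have total $M_\rho$-measure at most $2n^{-0.0001}$.

Finally, the pairs with $W(\lambda,\rho)<e^{-t}/p(n)$ have total probability at most $e^{-t}$. ∎

**Corollary 3.5.** *For large $n$ there are at least $\frac12p(n)^2e^{-n^{0.49}}$ standard pairs. All but $o(p(n))$ rows, and all but $o(p(n))$ columns, contain at least $\frac12p(n)e^{-n^{0.49}}$ of them.*

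*Proof.* By Theorem 3.1, the standard entries of $W$ have sum $(1-o(1))p(n)$. Hence their sum is at least $\frac12$ in all but $o(p(n))$ rows and columns. Each of them is at most $e^t/p(n)$. ∎

## §4. The law of large numbers for an arbitrary column

Let $\mathcal C$ be the set of 1-Lipschitz functions $\omega\ge|x|$ with $\int(\omega-|x|)\,dx\le2$, equipped with the uniform metric. The function $\omega-|x|$ is monotone on each half-line, so it is at most $2/|x|$. Hence $\mathcal C$ is compact.

The rescaled diagrams $\bar\lambda$ lie in $\mathcal C$. So do the curves $\bar\omega_\rho(x)=n^{-1/2}\omega_\rho(n^{1/2}x)$. Indeed, by Parseval's identity, the numbers $|a_j|^2$ in (0.4) form a probability distribution with mean 0 and variance $2n$.

**Theorem 4.1 (Law of large numbers for columns).** *For every continuous function $F$ on $\mathcal C$,*

$$\lim_{n\to\infty}\ \max_{\rho\in\mathbb Y_n}\big|\langle F(\bar\lambda)\rangle_\rho-\mathbb EF(\bar\omega_\rho)\big|=0.$$

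We use the coordinates

$$\Psi_\omega(s)=1-\frac{s^2}2\int e^{isx}(\omega(x)-|x|)\,dx,\qquad s\in\mathbb R.$$

This is the Fourier transform of $\frac12\omega''$. For a Young diagram, with $c(\square)$ denoting the content of a box,

$$\Psi_\lambda(s)=1-4\sin^2(s/2)\sum_{\square\in\lambda}e^{isc(\square)}. \tag{4.1}$$

Set $\gamma_k=\gamma_k(s)=2\sin(ks/2)/k$. Let $X_l(s)$ be the component that raises the degree by $l$ in the vertex operator

$$\exp\Big(i\sum_{k\ge1}\gamma_k\alpha_{-k}\Big)\exp\Big(i\sum_{k\ge1}\gamma_k\alpha_k\Big).$$

We need the known identity ([LT], [OP, §2])

$$X_0(s)\,s_\lambda=\Psi_\lambda(s)\,s_\lambda. \tag{4.2}$$

The definition of $X_l$ gives, for $k\ge1$,

$$[\alpha_k,X_l]=ik\gamma_kX_{l-k},\qquad[X_l,\alpha_{-k}]=ik\gamma_kX_{l+k}. \tag{4.3}$$

**Lemma 4.2.** *Between homogeneous components of $\Lambda$ of degrees at most $N$, every $X_l(s)$ has norm at most $1+Ns^2$. Moreover, $\|X_l(s)1\|^2\le ls^2$ for $l\ge1$.*

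*Proof.* For $l=0$, use (4.1). Let $l\ge1$. By (4.1)–(4.3), the nonzero entries of $X_{\pm l}$ in the Schur basis correspond to ribbons of length $l$, and have modulus $2|\sin(s/2)|$. Since there are $l$ hook diagrams of size $l$, this proves the second claim.

If a diagram has $h$ removable ribbons of length $l$, then it has $h+l$ addable ones. The removable ribbons correspond to the corners of the $l$-quotient, which has at most $N/l$ boxes. Thus $h\le N/l$ and $h\le\sqrt{2N}$. The Schur test bounds the norm by $|s|\sqrt{3N}\le1+Ns^2$. ∎

*Proof of Theorem 4.1.* For $u\ne0$, the functional $\omega\mapsto\Psi_\omega(u)$ is continuous on $\mathcal C$, because monotonicity makes the tails of the oscillatory integral uniformly small. These functionals separate points. By the Stone–Weierstrass theorem it suffices to take $F=\prod_{j=1}^d\Psi(u_j)$.

The corresponding operator is $F=\prod_jX_0(s_j)$, where $s_j=u_j/\sqrt n$. Constants below may depend on $u_1,\dots,u_d$.

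**Step 1: Poissonizing the multiplicities.** Fix $k$ with $m_k(\rho)\ge1$. Regard $f(m)=\langle F\rangle_\tau$ as a function of $m=m_k(\tau)$, the other multiplicities of $\tau$ being fixed. Let $\Delta$ be the forward difference, and put $\mathcal LF=k^{-1}[\alpha_k,[F,\alpha_{-k}]]$. By (1.1),

$$\langle\mathcal LF\rangle_\tau=(m+1)\Delta f(m)-m\Delta f(m-1).$$

So $\Delta f(m)$ is the average of $\langle\mathcal LF\rangle$ over the multiplicities $0,\dots,m$. Applying the same fact to $\mathcal LF$, we see that $|\Delta^2f(m)|$ is at most the maximum of $|\langle\mathcal L^2F\rangle|$ over these multiplicities.

Expand $\mathcal L^2F$ by (4.3), and use Lemma 4.2 together with $|k\gamma_k|\le C\min(k/\sqrt n,1)$. This gives

$$|\Delta^2f(m)|\le C\min\Big(\frac kn,\frac1k\Big)^2\Big(1+\frac{|\tau|}n\Big)^d\le\frac{Ck}{n^{3/2}}\Big(1+\frac{|\tau|}n\Big)^d.$$

Replace the multiplicities $m_k=m_k(\rho)$, one at a time, by independent Poisson variables $N_k$ with the same means. All cumulants of $\sum kN_k/n$ are at most 1, so its moments are bounded. Also $\mathbb E(N_k-m_k)^4\le4m_k^2$.

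By Taylor's formula and Cauchy–Schwarz, the $k$th replacement changes the expectation by at most $Ckm_kn^{-3/2}$. If $\tau$ denotes the partition with multiplicities $N_k$, then

$$\langle F\rangle_\rho=\mathbb E\langle F\rangle_\tau+O(n^{-1/2}).$$

**Step 2: Passing to Schur measures.** Put $t_k=\sqrt{km_k}\,e^{-i\phi_k}$, and consider the unit vector

$$v^\phi=\exp\Big(\sum_k\frac{t_k\mathbf p_k}k-\frac12\sum_km_k\Big).$$

The weights $|(v^\phi,s_\lambda)|^2$ form a Schur measure [Ok]. Expanding $v^\phi$ in the basis $\{v_\tau\}$ and averaging over the phases shows that

$$\mathbb E\langle F\rangle_\tau=\mathbb E(Fv^\phi,v^\phi).$$

We have $v^\phi=\mathcal U1$, where $\mathcal U$ is the unitary Weyl operator that shifts $\alpha_k$ by $t_k$ and $\alpha_{-k}$ by $\bar t_k$. Substituting these shifts in the vertex operator gives

$$\mathcal U^{-1}X_0(s)v^\phi=\sum_{l\ge0}\widehat\Gamma(-l)\,X_l(s)1,\qquad\Gamma(\theta)=e^{iV(\theta+s/2)-iV(\theta-s/2)}.$$

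The series converges because $\Gamma$ is entire.

So, under the Schur measure, $\Psi_\lambda(s)$ has mean

$$\widehat\Gamma(0)=\sum_j|a_j|^2e^{ijs}=\Psi_{\omega_\rho}(s).$$

By Lemma 4.2 its variance is at most

$$s^2\sum_{l\ge1}l\,|\widehat\Gamma(-l)|^2\le s^2\|\Gamma'\|_{L^2(d\theta/2\pi)}\le2s^2\sqrt{2n}.$$

For $s=s_j$ this is $O(n^{-1/2})$. By (4.1), all moments of $\Psi_\lambda(s_j)$ are bounded. Hence

$$(Fv^\phi,v^\phi)=F(\bar\omega_\rho)+O(n^{-1/4}),$$

uniformly in $\rho$ and $\phi$. ∎

**Corollary 4.3.** *Let $\rho\in\mathbb Y_n$ vary with $n$ so that $\max_kkm_k=o(n)$. Suppose that the measures $\sum_k\frac{km_k}n\delta_{k/\sqrt n}$ converge vaguely on $[0,\infty)$ to a measure $\varkappa$. Then $\bar\lambda$ converges uniformly, in probability, to the curve $\omega$ determined by*

$$\Psi_\omega(u)=\exp\Big(-\int\frac{2-2\cos uy}{y^2}\,\varkappa(dy)\Big). \tag{4.4}$$

*Proof.* Take $s=u/\sqrt n$. Then

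$$\Gamma(\theta)=\exp\Big(i\sum_k2\sqrt{km_k}\,\gamma_k\cos(k\theta+\phi_k)\Big).$$

Hence $\mathbb E\widehat\Gamma(0)=\prod_kJ_0(2\sqrt{km_k}\,\gamma_k)$, where $J_0$ is the Bessel function. The arguments tend to 0 uniformly and have a bounded sum of squares. So the product tends to (4.4).

By Bessel's inequality,

$$\sum_k|\partial_{\phi_k}\widehat\Gamma(0)|^2\le2u^2\max_k\frac{km_k}n\to0.$$

The Poincaré inequality on the torus shows that the variance of $\widehat\Gamma(0)$ tends to 0. Now apply Theorem 4.1 and the compactness of $\mathcal C$. ∎

Formula (4.4) is a Lévy–Khintchine formula. It says that $\frac12\omega''$ is a symmetric infinitely divisible law, whose jumps are the rescaled cycle lengths.

**Example 4.4.** a) For $\rho=(1^n)$ we get $\Psi_{\bar\omega_\rho}(u)\to J_0(2u)$. This is the Fourier transform of the arcsine law $\frac12\Omega''$.

b) For almost all $\rho$ we have $\varkappa(dy)=y\,dy/(e^{cy}-1)$ with $c=\pi/\sqrt6$, by [Ve] and (3.2). Then (4.4) equals $\sqrt6u/\sinh(\sqrt6u)$. This gives Vershik's curve $\omega(x)=\frac2c\log(2\cosh\frac{cx}2)$.

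c) For $\rho=(2^{n/4},1^{n/2})$ the limit is random. Given a uniform angle $\phi$, the measure $\frac12\omega''$ is the law of $\sqrt2\,(\cos\theta+\cos(2\theta+\phi))$ with $\theta$ uniform. Its third moment is a nonzero multiple of $\cos\phi$.

## §5. The central limit theorem for columns

Set $B=\max_kkm_k(\rho)$. All parts of $\rho$ are at most $B$, so $B\ge\sqrt n$. By (3.2), almost all $\rho\in\mathbb Y_n$ have $B=O(\sqrt n\log^2n)$.

**Theorem 5.1 (Central limit theorem for columns).** *Let $\rho\in\mathbb Y_n$ vary with $n$ so that $B=n^{1/2+o(1)}$. For a nonconstant real polynomial $f$, put*

$$\xi=\int f(x)\big(\bar\lambda(x)-|x|\big)\,dx.$$

*Under $M_\rho$ we have $\operatorname{Var}\xi=n^{-1/2+o(1)}$, and $(\xi-\langle\xi\rangle_\rho)/\sqrt{\operatorname{Var}\xi}$ converges in distribution to a standard Gaussian.*

We use the generators $\widetilde p_r$ of [IO, §2]. They are defined by

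$$\Psi_\lambda(s)=1+\sum_{r\ge2}\widetilde p_r(\lambda)\,\frac{(is)^r}{r!}.$$

Expanding (4.2) in powers of $s$ gives

$$\widetilde p_r=\sum_{j=2}^r\ \sum_{k_1+\dots+k_j=0}a_r(k_1,\dots,k_j)\,{:}\,\alpha_{k_1}\cdots\alpha_{k_j}{:}\,. \tag{5.1}$$

Here the $k_i$ are nonzero, and the colons place the factors with positive indices on the right. The coefficient $a_r$ is a homogeneous polynomial of degree $r-j$, equal to 1 when $j=r$.

**Proposition 5.2.** *The joint cumulant of $\widetilde p_{r_1},\dots,\widetilde p_{r_d}$ under $M_\rho$ is $O(B^{r_1+\dots+r_d-d+1})$, uniformly in $\rho$.*

*Proof.* Define cumulants of operators by the usual formula, keeping the factors of each moment in their given order. By multilinearity, we must sum the cumulants of $d$-tuples of monomials from (5.1).

Consider a tuple with nonzero cumulant. It has three properties.

(i) Each $\alpha_k$ occurs as often as $\alpha_{-k}$, because some product of moments is nonzero. Let $2e$ be the total number of factors.

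(ii) All indices are $O(B)$. Indeed, a monomial that does not annihilate $v_\tau$ removes boundedly many parts of $\tau$ and creates parts of the same total size.

(iii) The monomials cannot be split into two nonempty groups that use disjoint sets of values $|k|$. Otherwise the moments would factor and the cumulant would vanish.

By (1.1) and (ii), the cumulant is $O(B^e)$. Its coefficient is $O(B^{r_1+\dots+r_d-2e})$. It remains to show that there are $O(B^{e-d+1})$ such tuples.

Pair each factor $\alpha_k$, $k>0$, with a factor $\alpha_{-k}$. This gives a directed multigraph whose vertices are the monomials. The edge labels $k$ form a positive circulation, so no edge is a bridge.

Choose a pairing with the fewest connected components. If two components contained edges with equal labels, exchanging the heads of these edges would merge them. By (iii), the graph is therefore connected.

A circulation on a connected graph is determined by its values on the $e-d+1$ edges outside a spanning tree. There are boundedly many pairings, so (ii) gives the required count. ∎

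*Proof of Theorem 5.1.* We have $\xi=\sum_{j=2}^rb_jn^{-j/2}\widetilde p_j$ with fixed coefficients, where $r\ge3$ and $b_r\ne0$. By Proposition 5.2, the $d$th cumulant of $\xi$ is at most $n^{(1-d)/2+o(1)}$ in modulus.

The variance is the squared norm of the component of $\xi v_\rho$ orthogonal to $v_\rho$. To bound it below, let $\tau$ be obtained from $\rho$ by merging $r-1$ parts of distinct sizes $k_1,\dots,k_{r-1}>n/(2B)$. Different sets of sizes give different $\tau$.

The length drops by $r-2$, so only the top terms of $\widetilde p_r$ in (5.1) contribute to $(\xi v_\rho,v_\tau)$. They all have the same sign. By (1.1),

$$|(\xi v_\rho,v_\tau)|^2\ge b_r^2\,n^{-r}\,\frac n{2B}\prod_ik_im_{k_i}.$$

The parts exceeding $n/(2B)$ have total size at least $n/2$, and each $km_k$ is $o(n)$. Summing over $\tau$, we get $\operatorname{Var}\xi\ge c/B$ for some $c>0$.

Thus $\operatorname{Var}\xi=n^{-1/2+o(1)}$. For $d\ge3$, the $d$th cumulant of the standardized variable is at most $n^{1/2-d/4+o(1)}$, which tends to 0. The method of moments finishes the proof. ∎

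## §6. Discussion

By Markov's inequality, all but $o(p(n)^2)$ entries of the table satisfy $|\chi^\lambda_\rho|\le z_\rho^{1/2}p(n)^{-1/2+o(1)}$. Corollary 3.5 shows that $p(n)^{2-o(1)}$ entries attain this size. It has two further readings. Almost every Schur function of degree $n$ involves $p(n)^{1-o(1)}$ power sum monomials. Also, for almost every $\lambda$, the matrix of Kronecker coefficients $(g_{\lambda\mu\nu})_{\mu,\nu}$ has rank $p(n)^{1-o(1)}$, since its eigenvalues are the numbers $\chi^\lambda_\rho$.

The results of §§4–5 do not imply those of §3. A measure on an exponentially small fraction of $\mathbb Y_n$ can have the typical limit shape and Gaussian fluctuations. Theorem 2.2 excludes this because it allows arbitrary events, chosen separately for each cycle length.

We have not optimized the exponent $0.49$. However, the method needs a number of corrupted letters that grows like a power of $n$, and Lemma 3.4 loses a factor exponential in that number. It therefore does not show that a positive proportion of the table is nonzero, and Miller's question in that form is not settled here.
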